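\documentclass{article}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{fullpage}
\usepackage[colorlinks, linkcolor=red, citecolor=blue]{hyperref}

\newtheorem{claim}{Claim}[section]
\newtheorem{thm}{Theorem}
\newtheorem{prop}[claim]{Proposition}
\newtheorem{cor}[claim]{Corollary}
\newtheorem{lem}[claim]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[claim]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Ot}{\widetilde O}

\numberwithin{equation}{section}

\begin{document}

\title{Prime polynomials beyond the square-root barrier in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a power $q$ of $2$, with $q=2$ allowed, and a real number $\theta<32/63$. We show that the monic irreducible polynomials of degree $n$ in $\F_q[T]$ are equidistributed, with a power saving, among the reduced residue classes to every modulus of degree at most $\theta n$. The Riemann hypothesis for curves gives this only for $\theta<1/2$. It follows that more than half of the leading coefficients of a binary irreducible polynomial of large degree can be prescribed, which settles the analog of Legendre's conjecture over $\F_2[T]$ in large degree, and that Linnik's constant for $\F_2[T]$ is less than $2$. The main step also shows that the M\"obius function has level of distribution $2/3$ to arbitrary moduli.
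\end{abstract}

\section{Introduction}

Let $Q\in\F_q[T]$ be monic of degree $m$, let $r$ be coprime to $Q$, and consider the sum
$$\Psi(n;Q,r)=\sum_{\substack{f\in\M_n\\ f\equiv r\ (\mathrm{mod}\ Q)}}\Lambda(f),$$
where $\M_n$ is the set of monic polynomials of degree $n$ and $\Lambda$ is the von Mangoldt function. For every fixed $\theta<1$ one expects that
\begin{equation}\label{eq: conj}\Psi(n;Q,r)\sim\frac{q^n}{\varphi(Q)}\quad\mbox{uniformly for }m\le\theta n.\end{equation}
After reversing the order of the coefficients, the case $Q=T^m$ becomes the problem of counting primes (monic irreducible polynomials) with prescribed leading coefficients, that is, primes in a short interval.

Weil's Riemann hypothesis gives (\ref{eq: conj}) with an error $O(nq^{n/2})$, which suffices for $\theta<1/2$; see Rhin \cite{Rhi72} and Hsu \cite{Hsu96}. For $m\ge n/2$ this error exceeds the main term. The same barrier occurs over the integers, where the generalized Riemann hypothesis is not known to produce a prime between consecutive squares (Legendre's conjecture) or to give an exponent below $2$ in Linnik's theorem. See \cite{GWX26} for a recent derivation of the former, for large squares, from the ratios conjecture.

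Over $\F_q[T]$ the barrier has been passed when $q$ is large. Bank, Bary-Soroker and Rosenzweig \cite{BBR15} treated the limit $q\to\infty$ with $n$ fixed. For fixed $q$ and $n\to\infty$, Sawin and Shusterman \cite{SaSh22} proved (\ref{eq: conj}) for squarefree $Q$ and $\theta<\frac12+\frac1{126}$, provided that $q$ is a sufficiently large power of an odd prime. They asked whether their results extend to characteristic $2$. Bagshaw \cite{Bag24} allowed arbitrary $Q$ and $\theta<\frac12+\frac1{62}$, again for large powers of odd primes. Sawin \cite{Saw24} obtained every $\theta<1$ for squarefree $Q$, in any characteristic, once $q$ is large in terms of $\theta$. His theorem passes $1/2$ for $q>266$.

These fixed-field results rest on cohomological estimates whose Betti numbers grow exponentially with $n$, and $q$ must be large to absorb this growth. To our knowledge no $\theta>1/2$ was known over $\F_2$, and none was known for short intervals over any fixed field of even order. We obtain such an exponent for all moduli and all even $q$.

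\begin{thm}\label{thm: main} Let $q$ be a fixed power of $2$ and let $\theta<\frac{32}{63}=\frac12+\frac1{126}$. There is $\delta>0$ such that for every monic $Q\in\F_q[T]$ of degree $m\le\theta n$ and every $r$ coprime to $Q$,
$$\Psi(n;Q,r)=\frac{q^n}{\varphi(Q)}+O_{q,\theta}\left(q^{n-m-\delta n}\right).$$
\end{thm}

\begin{cor}\label{cor: linnik} With $q,\theta,Q,r$ as above, the number of primes of degree $n$ congruent to $r$ modulo $Q$ is $\frac{q^n}{n\varphi(Q)}\left(1+O(q^{-\delta n})\right)$ for some $\delta>0$. In particular, if $L>63/32$ and $\deg Q$ is large, then every reduced class modulo $Q$ contains a prime of degree at most $L\deg Q$.
\end{cor}

\begin{proof} We must discard the proper prime powers. Any two solutions of $x^2\equiv r\pmod Q$ satisfy $Q\mid(x_1+x_2)^2$, so they agree modulo a fixed polynomial of degree at least $m/2$. Hence the class contains $O(q^{(n-m)/2})$ squares in $\M_n$. There are $O(q^{n/3})$ higher powers in all of $\M_n$. Both quantities are negligible since $n-m\ge 31n/63$.
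\end{proof}

\begin{cor}\label{cor: short} Let $q,\theta$ be as above and let $l,k\ge0$ satisfy $l+k\le\theta n$. Prescribe arbitrary values for the coefficients of $T^{n-1},\ldots,T^{n-l}$ and of $T^{k-1},\ldots,T^0$, the constant term being nonzero if $k\ge1$. The number of primes of degree $n$ with these coefficients is
$$\frac{q^{n-l}}{n\varphi(T^k)}\left(1+O(q^{-\delta n})\right)$$
for some $\delta>0$. In particular, for fixed $\epsilon>0$ and large $n$, every $F\in\M_n$ admits a prime $P$ with $\deg(P-F)<\left(\frac{31}{63}+\epsilon\right)n$.
\end{cor}

\begin{proof} For $n\ge2$ the map $f\mapsto f^*=T^nf(1+1/T)$ is a bijection from the primes of degree $n$ to the irreducible polynomials of degree $n$ with constant term $1$. The conditions on $f$ say that $f^*$ lies in a given reduced class modulo $T^{l+1}(T+1)^k$. Apply Corollary \ref{cor: linnik}, with a slightly larger $\theta$, to each of the $q-1$ possible leading coefficients of $f^*$.
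\end{proof}

\begin{rem} For odd $q$ covered by \cite{Bag24}, and for squarefree moduli with $q$ large, the known exponents are better than ours. The new features of Theorem \ref{thm: main} are that $q$ may be as small as $2$ and that $Q$ is unrestricted. The only deep input is the Riemann hypothesis for curves.
\end{rem}

\begin{rem} We prove nothing for odd $q$. In characteristic $2$ every derivative is a square, and we work throughout with its square root, which has half the degree. In odd characteristic the corresponding polynomials range over a set too sparse for the argument of \S\ref{sec: weight}.
\end{rem}

\section{Outline of the proof}

Theorem \ref{thm: main} is a consequence of two estimates for the M\"obius function $\mu$. The first is the main new result.

\begin{thm}\label{thm: mobius} Let $q$ be a fixed power of $2$ and let $\eta>0$. There is $\delta>0$ with the following property. Let $Q\in\M_m$, let $r$ be coprime to $Q$, and let $n=m+\ell+z$, where the integers $\ell,z\ge0$ satisfy
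$$\ell\ge\eta n,\qquad 2\ell+z\ge m+\eta n.$$
Then
$$\sum_{\substack{a\in\M_z\\ (a,Q)=1}}\Bigg|\sum_{\substack{b\in\M_{m+\ell}\\ ab\equiv r\ (\mathrm{mod}\ Q)}}\mu(b)\Bigg|=O_{q,\eta}\left(q^{\ell+z-\delta n}\right).$$
\end{thm}

The case $z=0$ says that $\mu$ has power-saving cancellation over $\M_n$ in every reduced class to every modulus of degree at most $\theta n$, for any fixed $\theta<2/3$.

For the second estimate we need additive characters. If $K$ is a finite field of characteristic $2$, put $\psi_K(x)=(-1)^{\mathrm{Tr}_{K/\F_2}(x)}$, and write $\psi=\psi_{\F_q}$. Let $e_Q(x)$ be the value of $\psi$ at the coefficient of $T^{-1}$ in the expansion of $x/Q$ at infinity. We write $\bar b$ for the inverse of $b$ modulo $Q$, and $|f|=q^{\deg f}$.

\begin{thm}\label{thm: kloosterman} Let $q$ be a fixed power of $2$, let $Q\in\M_m$ and $c\in\F_q[T]$, and suppose that $0.9m\le j\le1.1m$. For every $\epsilon>0$,
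$$\sum_{\substack{b\in\M_j\\ (b,Q)=1}}\mu(b)e_Q(c\bar b)=O_{q,\epsilon}\left(q^{\epsilon m}\,|(c,Q)|\left(q^{15j/16}+q^{3j/5+7m/20}\right)\right).$$
\end{thm}

This is a weaker form, valid in characteristic $2$, of a bound proved by Bagshaw \cite{Bag24} for odd $q$. The way the two estimates are combined in \S\ref{sec: deduction} follows \cite{SaSh22,Bag24}.

\subsection{Notation and conventions}

From now on $q$ is a fixed power of $2$ and $R=\F_q[T]$. We write $R_{<k}$ for the additive group of polynomials of degree less than $k$, and $\mathcal P_k$ for the set of primes of degree $k$. We have $|\mathcal P_k|\ge q^k/2k$. Divisors and greatest common divisors are monic. The symbol $\E$ denotes an average.

Implied constants may depend on $q,\theta,\eta$, and $n$ is assumed large. We write $X\lesssim Y$, or $X=\Ot(Y)$, if $X=O_\epsilon(q^{\epsilon n}Y)$ for every $\epsilon>0$. For $f\neq0$ of degree $O(n)$ the number of divisors satisfies $\tau(f)\lesssim1$, and hence also $|f|/\varphi(f)\lesssim1$. We use these bounds without further comment. For $Q\in\M_m$ and $0\le k<m$, orthogonality gives
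\begin{equation}\label{eq: orth}q^{k-m}\sum_{h\in R_{<m-k}}e_Q\left(h(x+T^k)\right)=\begin{cases}1&\mbox{if $x$ is congruent modulo $Q$ to an element of }\M_k,\\0&\mbox{otherwise.}\end{cases}\end{equation}

We use the Riemann hypothesis for curves in two standard forms.

\medskip\noindent
{\bf (RH1)} Call two monic polynomials equivalent modulo $(M,l)$ if they are congruent modulo $M$ and have the same first $l$ coefficients after the leading one (missing coefficients count as $0$). The classes coprime to $M$ form a group of order $\varphi(M)q^l$. Every nontrivial character $\chi$ of this group, extended by zero, satisfies
$$\Big|\sum_{f\in\M_k}\Lambda(f)\chi(f)\Big|\le(\deg M+l)\,q^{k/2}\qquad(k\ge1).$$
See \cite{Rhi72} or \cite[\S2]{Gor20}.

\medskip\noindent
{\bf (RH2)} If $F\in K(x)$ has $k\ge1$ poles on the projective line, all of them simple, then $|\sum_x\psi_K(F(x))|\le2k|K|^{1/2}$, the sum being over the $x\in K$ that are not poles. See \cite{MoMo91}.

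\subsection{Deduction of Theorem \ref{thm: main}}\label{sec: deduction}

\begin{proof}[Proof of Theorem \ref{thm: main}] If $m\le0.49n$ the theorem follows from (RH1). So assume that $m>0.49n$, and also that $\theta\ge1/2$. Since $\Lambda(f)=-\sum_{b\mid f}\mu(b)\deg b$, we have
$$\Psi(n;Q,r)=-\sum_{j=0}^njS_j,\qquad S_j=\sum_{\substack{a\in\M_{n-j},\ b\in\M_j\\ ab\equiv r\ (\mathrm{mod}\ Q)}}\mu(b).$$
Fix $0<\eta<0.01$ so small that
\begin{equation}\label{eq: eta}61\theta+15\eta<31,\qquad 63\theta+12\eta<32,\end{equation}
and put $J=(3\theta-1+\eta)n$. We divide the sum into three ranges.

\emph{The range $j\le n-m$.} Let $\mu_j$ be the sum of $\mu(b)$ over the $b\in\M_j$ coprime to $Q$. Then
$$\sum_{j\ge0}\mu_jx^j=(1-qx)\prod_{P\mid Q}\left(1-x^{\deg P}\right)^{-1}.$$
Cauchy's estimate on $|x|=q^{-1/2}$ gives $\mu_j\lesssim q^{j/2}$, and differentiation at $x=1/q$ gives $-\sum_jj\mu_jq^{-j}=|Q|/\varphi(Q)$. In this range $S_j=q^{n-m-j}\mu_j$, so its contribution is $q^n/\varphi(Q)+\Ot(q^{(n-m)/2})$.

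\emph{The range $n-m<j\le J$.} Here $0.9m\le j\le1.1m$. By (\ref{eq: orth}) with $k=n-j$,
$$|S_j|\le\E_{h\in R_{<m-k}}\Bigg|\sum_{b\in\M_j,\ (b,Q)=1}\mu(b)e_Q(hr\bar b)\Bigg|.$$
The term $h=0$ contributes $\Ot(q^{n-m-j/2})$. A divisor $D$ of $Q$ has at most $q^{m-k}/|D|$ nonzero multiples in $R_{<m-k}$, so $\sum_{h\ne0}|(h,Q)|\lesssim q^{m-k}$. Theorem \ref{thm: kloosterman} therefore gives
$$S_j\lesssim q^{n-m-j/2}+q^{15J/16}+q^{3J/5+7\theta n/20}.$$
By (\ref{eq: eta}) the last two exponents are at most $(1-\theta-\delta)n$ for some $\delta>0$.

\emph{The range $j>J$.} Put $\ell=j-m$ and $z=n-j$. Then $\ell\ge\eta n$ and $2\ell+z=j+n-2m\ge m+\eta n$. Theorem \ref{thm: mobius} gives $S_j=O(q^{n-m-\delta n})$.

Summing over $j$ and decreasing $\delta$ completes the proof.
\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm: mobius}}\label{sec: outline}

We cut each progression into families on which a suitable derivative is constant. This device appears in the work of Poonen \cite{Poo03} on squarefree values, of Conrad, Conrad and Gross \cite{CCG08} and Sawin and Shusterman \cite{SaSh22} on the M\"obius function, and of Entin \cite{Ent24} on discriminants. On such a family $\mu$ is a product of periodic functions, one for each prime factor of the derivative. The family is much shorter than the common period, and we cannot estimate the resulting sum in general when $q$ is small. We can estimate it when all prime factors of the derivative are small. The new point is that a progression can be cut up in many different directions, and that almost every element lies in the expected number of families with such a derivative.

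Every $f\in R$ is uniquely of the form $f=f_0^2+Tf_1^2$. Put $\partial f=f_1$, so that $f'=(\partial f)^2$. The map $\partial$ is additive, and
\begin{equation}\label{eq: partial}\partial(v^2f)=v\,\partial f,\qquad \partial(fg)=f_0g_1+f_1g_0.\end{equation}

We now fix the data of Theorem \ref{thm: mobius}. Write $Q=Q_1Q_2^2$ with $Q_1,Q_2$ monic and $Q_1$ squarefree. Put $Q^*=Q_1Q_2$, so that $QQ_1=(Q^*)^2$. Define
$$d=\lfloor\eta n/100\rfloor,\qquad\gamma=\ell-12d+1,\qquad N=\deg Q^*+\ell-6d=\deg Q^*+\gamma+6d-1.$$
The hypotheses of the theorem imply
\begin{equation}\label{eq: room}\gamma\ge88d,\qquad 2\gamma+z\ge m+76d.\end{equation}
For $a$ coprime to $Q$ let $\mathcal B_a=\{b\in\M_{m+\ell}:ab\equiv r\ (\mathrm{mod}\ Q)\}$, a coset of $QR_{<\ell}$. Let $\mathcal G$ be the set of primes of degree $\gamma$ not dividing $Q$, so that $q^\gamma\lesssim|\mathcal G|$. For $b\in\mathcal B_a$ and $g\in\mathcal G$ the polynomial $bQ_1g$ is monic of degree $2N+1$, and we set
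$$W=W(b,g)=\partial(bQ_1g)\in\M_N.$$
By (\ref{eq: partial}),
\begin{equation}\label{eq: shift}W(b+Qx,g)=W(b,g)+Q^*\partial(xg).\end{equation}
In particular $W$ is constant on the \emph{line} $\{b+Qgu^2:u\in R_{<6d}\}$. For each $g$ these lines partition $\mathcal B_a$.

Write $N=\kappa+sd$ with $d\le\kappa<2d$, so that $1\le s=O(1)$. Choose $k\in\M_\kappa$ and $P_1,\ldots,P_s\in\mathcal P_d$ uniformly and independently, and for $F\in\M_N$ define
$$\nu(F)=q^N\cdot\mathrm{Prob}(kP_1\cdots P_s=F).$$
A given $F$ arises from $O(1)$ tuples, so $\nu\lesssim1$. The unrestricted factor $k$ is included so that $\nu$ has no bias to small moduli.

Below, $\E_b$ and $\E_g$ are the averages over $\mathcal B_a$ and $\mathcal G$, and $\E_a$ stands for $q^{-z}\sum_{a\in\M_z,\,(a,Q)=1}$. The last has total mass at most $1$, which is all that is needed for the Cauchy--Schwarz inequality. We write $\P$ for the measure on triples $(a,b,g)$ given by $\E_{a,b,g}$.

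\begin{prop}\label{prop: lines} We have $\E_{a,g}\left|\E_b\,\mu(b)\nu(W(b,g))\right|\lesssim q^{-d/2^{s+1}}$.\end{prop}

\begin{prop}\label{prop: weight} We have $\E_{a,b}\left|\E_g\,\nu(W(b,g))-1\right|^2\lesssim q^{-d/16}$.\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: mobius}] For every $a$,
$$|\E_b\,\mu(b)|\le\E_g\left|\E_b\,\mu(b)\nu(W(b,g))\right|+\E_b\left|\E_g\,\nu(W(b,g))-1\right|.$$
Apply $\E_a$, the two propositions and Cauchy--Schwarz. We get $\E_a|\E_b\,\mu(b)|\lesssim q^{-d/2^{s+1}}+q^{-d/32}$. Since $d\gg n$ and $s=O(1)$, this is the assertion.
\end{proof}

The estimate on a single line is proved in \S\ref{sec: line}. Proposition \ref{prop: lines} is deduced from it in \S\ref{sec: prelim}, and Proposition \ref{prop: weight} is proved in \S\ref{sec: weight}. The proof of Theorem \ref{thm: kloosterman}, in \S\ref{sec: kloosterman}, is independent of these sections.

\section{Cancellation in $\mu(A^2+TB^2)$ for fixed $B$}\label{sec: line}

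We begin with an explicit formula for $\mu$. Residue formulas of this kind in characteristic $2$ go back to Conrad, Conrad and Gross \cite{CCG08}; see also Carmon \cite{Car15} for an approach through Berlekamp's discriminant. We need the exact local factors, so we derive the formula from Swan's theorem.

Let $\mathcal O$ be the ring of integers of the unramified extension of $\mathbb Q_2$ with residue field $\F_q$. Swan's theorem \cite[Theorem 1]{Swa62} states that if $H\in\mathcal O[T]$ is monic with squarefree reduction $h$, then $\mu(h)=(-1)^{\deg h}$ if and only if $\disc H$ is a square in $\mathcal O$. By Hensel's lemma, $1+4y$ is a square in $\mathcal O$ if and only if $\psi(y\bmod 2)=1$.

We write $\Res_BF$ for the sum of the residues of $F\,dT$ at the distinct roots of $B$.

\begin{lem}\label{lem: formula} Let $N\ge1$ and let $B\in\M_N$ and $A\in R_{<N+1}$ be coprime. Then
$$\mu(A^2+TB^2)=\varepsilon_N\,\psi(\Res_B\Omega),\qquad\Omega=\frac{TA'B'}{AB}+\frac{T^3B'^3}{A^2B}+\frac{TA'^3}{AB^2},$$
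where $\varepsilon_N=\pm1$ depends only on $N$ and $q$.
\end{lem}

\begin{proof} The polynomial $A^2+TB^2$ is coprime to its derivative $B^2$, so it is squarefree. Lift $A,B$ to $\mathcal O[T]$, keeping $B$ monic of degree $N$ and $\deg A\le N$. Put
$$H=TB^2-A^2,\qquad\rho=A/B,\qquad x=\rho\rho'.$$
If $\xi$ is a root of $H$ then $B(\xi)$ is a unit, $x(\xi)$ is integral, and $H'(\xi)=B(\xi)^2(1-2x(\xi))$. Hence, up to the square of a unit of $\mathcal O$, the discriminant of $H$ equals
\begin{equation}\label{eq: disc}(-1)^N\prod_\xi(1-2x(\xi))\equiv(-1)^N\left(1-2p_1+2p_1^2-2p_2\right)\pmod8,\end{equation}
where $p_i=\sum_\xi x(\xi)^i\in\mathcal O$. We compute $p_1$ and $p_2$ modulo $4$.

The function $T-\rho^2$ has a simple zero at each $\xi$, its derivative is $1-2x$, and $x(\xi)^2=\xi\rho'(\xi)^2$. Therefore
$$p_1=\Res_H\frac{x-2T\rho'^2}{T-\rho^2},\qquad p_2=\Res_H\frac{T\rho'^2(1-2x)}{T-\rho^2}.$$
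Both functions are $O(T^{-2})$ at infinity, and all their poles are roots of $H$ or $B$. Put $\sigma=B/A$ and $\lambda=\sigma'/\sigma$. The residue theorem gives
$$p_1=-\Res_B\frac{\lambda+2T\lambda^2}{1-T\sigma^2},\qquad p_2=\Res_B\frac{T\lambda^2+2T\lambda^3\sigma^{-2}}{1-T\sigma^2}.$$

Let $\mathcal R$ be the localization of $\mathcal O[T]$ at the polynomials whose reduction is coprime to that of $B$. For $G\in\mathcal R$ the number $\Res_B(G/B^i)$ is the coefficient of $T^{iN-1}$ in the remainder of $G$ modulo $B^i$. Thus on $\mathcal R[1/B]$ the functional $\Res_B$ takes values in $\mathcal O$ and commutes with reduction modulo $2$, and it vanishes on $\mathcal R$. Now $\sigma,\sigma\lambda\in\mathcal R$, and $1-T\sigma^2=-H/A^2$ is a unit of $\mathcal R$. Expanding its inverse as a geometric series, we obtain
\begin{equation}\label{eq: p1p2}p_1=-\Res_B(\lambda+2T\lambda^2),\qquad p_2=\Res_B\left(T\lambda^2+2T^2\lambda^3+2T^3\lambda^3\sigma^2+2T\lambda^3\sigma^{-2}\right).\end{equation}

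Write $\lambda=\beta-\alpha$ with $\alpha=A'/A\in\mathcal R$ and $\beta=B'/B$. The expansion at infinity shows that $\Res_BT^{i-1}\beta^i=N^i$. Hence $\Res_B\lambda=N$ and
$$\Res_BT\lambda^2=N^2-2\Res_BT\alpha\beta.$$
In particular $p_1\equiv-N-2N^2\equiv N\pmod4$. The last three terms of $p_2$ carry a factor $2$, so we may evaluate their residues in characteristic $2$.

First, $\alpha'=\alpha^2$ and $\beta'=\beta^2$, so $T^2\lambda^3=T^2\beta^3+(T^2\alpha\beta)'+T^2\alpha^3$. It follows that $\Res_BT^2\lambda^3=N^3=N$. Second, $T^3\lambda^3\sigma^2$ differs from $T^3B'^3/(A^2B)$ by a function regular at the roots of $B$. Third,
$$T\lambda^3\sigma^{-2}=\frac{T(A'B+AB')^3}{AB^5}=\frac{TA'^3}{AB^2}+\frac{TG}{B^5},$$
where $G$ is a polynomial of degree at most $5N-3$. The residue theorem gives $\Res_B(TG/B^5)=0$.

Substituting in (\ref{eq: p1p2}) yields $p_2\equiv N^2+2N+2\Res_B\Omega\pmod4$. So (\ref{eq: disc}) is congruent to
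$$(-1)^N(2N+1)+4\Res_B\Omega\pmod8.$$
Write $(-1)^N(2N+1)=1+4c_N$ with $c_N\in\mathbb Z$. Swan's theorem gives the lemma with $\varepsilon_N=-\psi(c_N)$.
\end{proof}

\begin{cor}\label{cor: local} Let $N\ge1$ and $B\in\M_N$. There are functions $\chi_P:R\to\{0,\pm1\}$, indexed by the primes $P\mid B$, such that
$$\mu(A^2+TB^2)=\varepsilon_N\prod_{P\mid B}\chi_P(A)\qquad(A\in R_{<N+1}).$$
If $P$ divides $B$ exactly $i$ times, then $\chi_P$ is periodic modulo $P^{2i}$. If $i=1$, then $\chi_P(A)=0$ for $P\mid A$, and otherwise
\begin{equation}\label{eq: local}\chi_P(A)=\psi_{R/P}\left(\frac{(A'^2+TB'^2)^3}{B'^4A^2}\right).\end{equation}
\end{cor}

\begin{proof} Put $\chi_P(A)=0$ if $P\mid A$, and $\chi_P(A)=\psi(\Res_P\Omega)$ otherwise. A common factor of $A$ and $B$ makes $A^2+TB^2$ non-squarefree, so the product formula follows from Lemma \ref{lem: formula}. The class of $A$ modulo $P^{2i}$ determines that of $A'$, and this gives the periodicity.

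Let $i=1$ and let $\xi$ be a root of $P$. Then $B^2=B'(\xi)^2(T-\xi)^2+O((T-\xi)^4)$. Since $A''=0$, the residue of $\Omega\,dT$ at $\xi$ is the value at $\xi$ of
$$\frac{TA'}A+\frac{T^3B'^2}{A^2}+\frac{A'^3}{AB'^2}+\frac{TA'^4}{A^2B'^2}.$$
As $\psi_{R/P}(y)=\psi_{R/P}(y^2)$, we may square the first and third terms. This gives (\ref{eq: local}).
\end{proof}

The next lemma uses van der Corput differencing for a modulus with small prime factors, as in Heath-Brown \cite{HB78a} and Graham and Ringrose \cite{GrRi90}.

\begin{lem}\label{lem: vdc} Let $B=kP_1\cdots P_s\in\M_N$, where $s\ge1$, $\deg k<2d$, and the $P_i$ are distinct primes of degree $d$ not dividing $k$. Suppose that $\deg A\le N$, $\deg v+6d-1\le N$ and $P_1\nmid v$. Then
$$\E_{u\in R_{<6d}}\,\mu\left((A+vu)^2+TB^2\right)=O_s\left(q^{-d/2^{s+1}}\right).$$
\end{lem}

\begin{proof} Put $P=P_1$ and $A_u=A+vu$. Let $M_1=k^2$, and $M_i=P_i^2$ for $2\le i\le s$. By Corollary \ref{cor: local} the summand is $\chi_P(A_u)F_1(u)\cdots F_s(u)$, where $F_i$ takes values in $\{0,\pm1\}$ and is periodic modulo $M_i$.

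The squares in $R/P^2$ form a subfield $K$, which reduction modulo $P$ identifies with $R/P$. The map $h\mapsto vh\bmod P^2$ is a bijection from the subgroup $M_iR_{<2d}$ of $R_{<6d}$ onto $R/P^2$. Let $H_i\subset M_iR_{<2d}$ be the preimage of $K$. We replace $u$ by $u+h_1+\cdots+h_s$ and average over $h_i\in H_i$. For fixed $u$, the factor $F_i$ does not depend on $h_i$. Applying Cauchy--Schwarz once in each variable $h_i$ removes these factors, and shows that the $2^s$-th power of the average over $h_1,\ldots,h_s$ is at most
\begin{equation}\label{eq: cube}\E_{x,y_1,\ldots,y_s\in K}\prod_{\omega\in\{0,1\}^s}\chi_P(A_u+x+\omega_1y_1+\cdots+\omega_sy_s).\end{equation}

Adding an element of $K$ to $A_u$ does not change $A_u'$ modulo $P$. By (\ref{eq: local}) there is therefore $c_u\in K$ such that
$$\chi_P(A_u+x)=\psi_K\left(\frac{c_u}{A_u+x}\right)\qquad(x\in K),$$
where on the right $A_u$ is reduced modulo $P$ and the value at the pole is $0$. We have $c_u=0$ exactly when $A_u'^2\equiv TB'^2\pmod P$. As $u$ varies, $A_u$ is uniformly distributed modulo $P^2$, so $A_u'$ is uniformly distributed modulo $P$. Hence $c_u=0$ for a proportion $q^{-d}$ of the $u$.

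Suppose that $c_u\ne0$. For all but a proportion $O_s(q^{-d})$ of the tuples $(y_i)$, the $y_i$ are linearly independent over $\F_2$. For these tuples the product in (\ref{eq: cube}) is $\psi_K$ of a rational function of $x$ with $2^s$ distinct simple poles. By (RH2), the quantity (\ref{eq: cube}) is $O_s(q^{-d/2})$. Taking $2^s$-th roots and averaging over $u$ proves the lemma.
\end{proof}

\section{The polynomials $W(b,g)$: preliminaries}\label{sec: prelim}

In this section and the next we use the notation of \S\ref{sec: outline}. We first collect what we need about the distribution of $W$.

\begin{lem}\label{lem: onto} Let $g\in\mathcal G$ and $i\ge1$. The additive map $x\mapsto\partial(xg)$ sends $R_{<\gamma+2i-1}$ onto $R_{<\gamma+i-1}$.
\end{lem}

\begin{proof} The image lies in $R_{<\gamma+i-1}$ because $\deg(xg)\le2(\gamma+i-1)$. We have $\partial(xg)=0$ exactly when $xg$ is a square. Since $g$ is prime, this means that $x=gu^2$ with $u\in R_{<i}$. So the kernel has $q^i$ elements and the image has $q^{\gamma+i-1}$.
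\end{proof}

\begin{lem}\label{lem: distribution}
\begin{enumerate}
\item[(i)] Fix $a$ and $g$. As $b$ ranges over $\mathcal B_a$, the polynomial $W$ is uniformly distributed over the elements of $\M_N$ in one residue class modulo $Q^*$.
\item[(ii)] For $0<t\le d$ we have $\P\left(\deg(W,Q^*)\ge t\right)\lesssim q^{-t/2}$.
\item[(iii)] For every function $F:\M_N\to\mathbb C$,
$$\left(\E_{a,b,g}|F(W)|\right)^2\lesssim\left(1+q^{m-\gamma-z}\right)\E_{V\in\M_N}|F(V)|^2.$$
\end{enumerate}
\end{lem}

\begin{proof} {\bf (i).} Combine (\ref{eq: shift}) with the case $i=6d$ of Lemma \ref{lem: onto}. In that case the domain is $R_{<\ell}$ and the image is $R_{<N-\deg Q^*}$.

{\bf (ii).} Fix $a,b$ and write $bQ_1=c_0^2+Tc_1^2$, so that $W=c_0g_1+c_1g_0$. No prime factor of $Q$ divides $bQ_1$ twice, so $(c_0,c_1,Q^*)=1$. Let $D\mid Q^*$ have degree at least $t$. We can write $D=D_0D_1$ with $(D_0,c_0)=(D_1,c_1)=1$, and one of the two factors has degree at least $t/2$. If $D\mid W$, then $g_0$ determines $g_1$ modulo $D_0$, and $g_1$ determines $g_0$ modulo $D_1$.

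At the cost of a factor $\Ot(1)$ we may let $g$ range over all of $\M_\gamma$. Then $g_0,g_1$ are independent and uniform on translates of $R_{<\lceil\gamma/2\rceil}$ and $R_{<\lfloor\gamma/2\rfloor}$. So $D\mid W$ with probability at most $q^{-t/2}$. Now sum over $D$.

{\bf (iii).} Since $QQ_1=(Q^*)^2$, the rule $L(y)=\partial(rQ_1y)$ defines an additive map $L:R/Q\to R/Q^*$. Write $rQ_1=c_0^2+Tc_1^2$. As in (ii) we have $(c_0,c_1,Q^*)=1$, and $L(y)=c_0y_1+c_1y_0$, so $L$ is surjective. The residue class in (i) is $L(g\bar a)$.

Let $p(y)=\P(g\bar a\equiv y\bmod Q)$. To bound $\sum_yp(y)^2$ we count the solutions of $a\tilde g\equiv\tilde ag\pmod Q$. There are at most $q^{z+\gamma}$ choices for $a,\tilde g$. There are then at most $1+q^{z+\gamma-m}$ choices for the product $\tilde ag$, and each has $\Ot(1)$ factorizations. Hence
$$\sum_yp(y)^2\lesssim q^{-z-\gamma}+q^{-m}.$$
Let $F^*(x)$ be the average of $|F|$ over the elements of $\M_N$ in the class $x$ modulo $Q^*$. By (i), $\E_{a,b,g}|F(W)|=\sum_yp(y)F^*(L(y))$. The fibers of $L$ have equal size, so
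$$\sum_yF^*(L(y))^2\le q^m\,\E_{V\in\M_N}|F(V)|^2.$$
The assertion follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: lines}] Since $W$ is constant on lines,
$$\E_b\,\mu(b)\nu(W)=\E_b\left(\nu(W)\,\E_{u\in R_{<6d}}\,\mu(b+Qgu^2)\right).$$
Call $(a,b,g)$ \emph{bad} if $g\mid b$, or if some $P\in\mathcal P_d$ satisfies $P\mid(W,Q^*)$ or $P^2\mid W$. The event $g\mid b$ has measure at most $q^{-\gamma}$, because $g\nmid Q$ and $\gamma\le\ell$. By Lemma \ref{lem: distribution}(ii), the event that $(W,Q^*)$ has a prime factor of degree $d$ has measure $\Ot(q^{-d/2})$. For each $P\in\mathcal P_d$ not dividing $Q^*$, Lemma \ref{lem: distribution}(i) gives $\P(P^2\mid W)\le q^{-2d}$. As $\nu\lesssim1$, the bad triples contribute $\Ot(q^{-d/2})$.

Suppose that $(a,b,g)$ is not bad and that $\nu(W)\ne0$. Then $W=kP_1\cdots P_s$, where $\deg k<2d$ and the $P_i$ are distinct primes of degree $d$ that do not divide $kQg$. The polynomial $Q_1g$ is squarefree and coprime to $b+Qgu^2$ for every $u$. Write $bQ_1g=A^2+TW^2$, so that $\deg A\le N$, and put $v=Q^*g$. Then
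$$\mu(b+Qgu^2)=\mu(Q_1g)\,\mu\left((A+vu)^2+TW^2\right).$$
We have $\deg v+6d-1=N$, so Lemma \ref{lem: vdc} applies with $B=W$. It bounds the average over $u$ by $O(q^{-d/2^{s+1}})$.
\end{proof}

\section{The polynomials $W(b,g)$: removing the weight}\label{sec: weight}

We prove Proposition \ref{prop: weight} by reducing it to the distribution of $\nu$ in progressions of length $q^\gamma$. These are in general too short for (RH1) to apply to each one. A mean square estimate is enough, because Lemma \ref{lem: distribution}(iii) shows that the progressions we meet are well spread.

For $M\ne0$ with $\deg M+\gamma\le N$, and for $V\in\M_N$, put
$$\Delta_M(V)=\E_{y\in R_{<\gamma}}\,\nu(V+My)-1.$$

\begin{lem}\label{lem: variance} There is a function $\Delta_M^\flat$ on $\M_N$ such that $\E_{V\in\M_N}|\Delta_M^\flat(V)|^2\lesssim q^{2d-\gamma}$ and
$$\Delta_M(V)=\Delta_M^\flat(V)+\Ot\left(q^{-d/2}\right)\quad\mbox{whenever }\deg(V,M)\le d/2.$$
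\end{lem}

\begin{proof} We may assume that $M$ is monic. Put $\Delta_M^\flat(V)=0$ if $\deg(V,M)>d/2$. Now let $D=(V,M)$ have degree at most $d/2$, and put $M_0=M/D$, $V_0=V/D$ and $l=N-\deg M-\gamma$.

Every element of $V+MR_{<\gamma}$ has greatest common divisor $D$ with $M$, and $D$ is coprime to all primes of degree $d$. So $kP_1\cdots P_s$ lies in this set if and only if $k=Dk_0$ and $k_0P_1\cdots P_s\in V_0+M_0R_{<\gamma}$. The last condition says that $k_0P_1\cdots P_s$ is equivalent to $V_0$ modulo $(M_0,l)$. Let $\Gamma$ be the group of classes in (RH1) for this modulus. Its order is $\varphi(M_0)q^l\le q^{N-\gamma}$. Since $q^{N-\gamma}=|D||M_0|q^l$, orthogonality gives
$$1+\Delta_M(V)=\frac{|M_0|}{\varphi(M_0)}\sum_{\chi\in\widehat\Gamma}\overline{\chi(V_0)}\left(\E_{k_0\in\M_{\kappa-\deg D}}\,\chi(k_0)\right)\left(\E_{P\in\mathcal P_d}\,\chi(P)\right)^s.$$

We have $\kappa-\deg D\ge d/2$. By inclusion-exclusion, the proportion of $k_0$ coprime to $M_0$ is $\varphi(M_0)/|M_0|+\Ot(q^{-d/2})$. The proportion of $P$ coprime to $M_0$ is $1-\Ot(q^{-d})$. So the trivial character contributes $1+\Ot(q^{-d/2})$.

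Define $\Delta_M^\flat(V)$ to be the contribution of the other characters. For these, (RH1) gives $\E_P\,\chi(P)\lesssim q^{-d/2}$, and we bound the average over $k_0$ by $1$. For fixed $D$, each element of $\Gamma$ is the class of at most $q^\gamma$ polynomials $V_0$. By Parseval's identity,
$$\sum_{V\in\M_N,\ (V,M)=D}|\Delta_M^\flat(V)|^2\lesssim q^\gamma|\Gamma|^2q^{-sd}\le q^{N+\kappa-\gamma}.$$
Sum over $D$ and recall that $\kappa<2d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: weight}] Put $\Phi_g(b)=\nu(W(b,g))-1$. This function is real and $\Phi_g\lesssim1$. Give the functions on $\mathcal B_a$ the inner product defined by $\E_b$. The quantity to be bounded is
$$X=\E_a\,\E_{g,\tilde g\in\mathcal G}\langle\Phi_g,\Phi_{\tilde g}\rangle.$$

For $x\in R_{<\gamma+1}$ the set $\{Qxu^2:u\in R_{<6d}\}$ is a subgroup of $QR_{<\ell}$. Hence the operator
$$\Pi_x\Phi(b)=\E_{u\in R_{<6d}}\,\Phi(b+Qxu^2)$$
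is an orthogonal projection. Since $\Pi_{\tilde g}\Phi_{\tilde g}=\Phi_{\tilde g}$, we have
$$\langle\Phi_g,\Phi_{\tilde g}\rangle=\langle\Pi_{\tilde g}\Phi_g,\Phi_{\tilde g}\rangle\lesssim\|\Pi_{\tilde g}\Phi_g\|.$$
We apply Cauchy--Schwarz, and then use positivity to extend the average over $\tilde g\in\mathcal G$ to all $x\in R_{<\gamma+1}$, at the cost of a factor $\Ot(1)$. This gives
$$X^2\lesssim\E_{a,g}\,\E_x\|\Pi_x\Phi_g\|^2=\E_{a,b,g}\,\E_u\left(\Phi_g(b)\,\E_x\,\Phi_g(b+Qxu^2)\right).$$
By (\ref{eq: partial}) and (\ref{eq: shift}) we have $W(b+Qxu^2,g)=W(b,g)+Q^*u\,\partial(xg)$. By Lemma \ref{lem: onto} with $i=1$, the polynomial $\partial(xg)$ is uniformly distributed on $R_{<\gamma}$. Separating the term $u=0$, we obtain
\begin{equation}\label{eq: X}X^2\lesssim q^{-6d}+\E_{0\ne u\in R_{<6d}}\,\E_{a,b,g}\left|\Delta_{Q^*u}(W)\right|.\end{equation}
Here $\deg(Q^*u)+\gamma\le N$, as required.

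If $\deg(W,Q^*u)>d/2$, then $\deg(W,Q^*)>d/4$ or $\deg(W,u)>d/4$. The first event has measure $\Ot(q^{-d/8})$ by Lemma \ref{lem: distribution}(ii). For fixed $W$ the second holds for a proportion $\Ot(q^{-d/4})$ of the $u$, since a given divisor $D$ of $W$ divides at most a proportion $|D|^{-1}$ of them. As $\Delta_M\lesssim1$, these cases contribute $\Ot(q^{-d/8})$ to (\ref{eq: X}).

In the remaining cases Lemma \ref{lem: variance} replaces $\Delta$ by $\Delta^\flat$, with an error $\Ot(q^{-d/2})$. For each $u\ne0$, Lemma \ref{lem: distribution}(iii) and (\ref{eq: room}) give
$$\left(\E_{a,b,g}\left|\Delta^\flat_{Q^*u}(W)\right|\right)^2\lesssim q^{2d-\gamma}+q^{2d+m-2\gamma-z}\ll q^{-74d}.$$
Therefore $X^2\lesssim q^{-d/8}$.
\end{proof}

\section{Kloosterman sums weighted by $\mu$}\label{sec: kloosterman}

It remains to prove Theorem \ref{thm: kloosterman}. We follow the method of Garaev \cite{Gar10} and of Fouvry and Shparlinski \cite{FoSh11}, which Bagshaw \cite{Bag24} carried over to odd $q$. The one real difference is that Kloosterman sums to prime power moduli can fail to have square-root cancellation in characteristic $2$.

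In this section $\lesssim$ hides factors $q^{\epsilon m}$, and $G=|(c,Q)|$. A variable that is inverted is understood to be coprime to $Q$. The letters $s,t,u,v$ are reused with new meanings.

\begin{lem}\label{lem: kl} For $0\le t\le7m/4$ we have $\sum_{x\in\M_t}e_Q(c\bar x)\lesssim Gq^{3m/4}$.
\end{lem}

\begin{proof} If $t\ge m$, the sum is $q^{t-m}$ times a Ramanujan sum, which has absolute value at most $G$. If $t<m$, then by (\ref{eq: orth}) it suffices to show that
$$\sum_{x\bmod Q}e_Q(c\bar x+hx)\lesssim G|Q|^{3/4}\quad\mbox{for all }h.$$
By the Chinese remainder theorem it is enough to prove the bound $4G|Q|^{3/4}$ for $Q=P^k$. This is trivial if $Q\mid c$. If $P$ divides $c$ exactly $i$ times with $0<i<k$, then the sum vanishes unless $P^i\mid h$, in which case it is $|P|^i$ times a sum of the same kind modulo $P^{k-i}$. So we may assume that $P\nmid c$. The case $k=1$ follows from (RH2).

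Let $k\ge2$ and $i=\lfloor k/2\rfloor$, so that $3i\ge k$. For $w\in P^iR$, replacing $x$ by $x(1+w)$ changes $c\bar x+hx$ modulo $Q$ by
$$(hx+c\bar x)w+c\bar xw^2,$$
which is additive in $w$. Averaging over $w$, we may restrict the sum to the set $\mathcal X$ of those $x$ for which $e_Q$ of this expression equals $1$ for all $w\in P^iR$.

Taking $w\in P^{k-i}R$ shows that $hx^2\equiv c\pmod{P^i}$ for $x\in\mathcal X$. So if $x,\tilde x\in\mathcal X$, then $P\nmid h$ and $x\equiv\tilde x\pmod P$. Since $2i+1\ge k$, the terms $c\bar xw^2$ for $x$ and for $\tilde x$ agree modulo $Q$. Hence the two coefficients of $w$ agree modulo $P^{k-i}$, which says that
$$(x+\tilde x)\left((hx^2+c)+hx(x+\tilde x)\right)\equiv0\pmod{P^{k-i}}.$$
Let $v$ be the $P$-adic valuation of $x+\tilde x$. If $v<i$, the left side has valuation $2v$, so $v\ge(k-i)/2\ge k/4$. Otherwise $v\ge i\ge k/4$. Thus $|\mathcal X|\le|P|^{3k/4}$.
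\end{proof}

For $s\le m$ and $\xi\in R/Q$, let $I_s(\xi)$ be the number of $(x,y)\in\M_s^2$ with $\bar x+\bar y\equiv\xi\pmod Q$. Put $C(s)=q^{-4s}\sum_\xi I_s(\xi)^2$. The following bound is due to Heath-Brown \cite{HB78b} over the integers, and appears in \cite{Bag24} for odd $q$.

\begin{lem}\label{lem: energy} For $s\le m$ we have $C(s)\lesssim q^{-2s}+q^{-(s+m)/2}$.
\end{lem}

\begin{proof} The elements of $\M_s$ are distinct modulo $Q$, so $I_s(0)\le q^s$. Let $\xi\ne0$ and write $D=(\xi,Q)$, $Q=DQ_0$ and $\xi=D\xi_0$. A pair counted by $I_s(\xi)$ satisfies $x+y\equiv\xi xy\pmod Q$, so $x+y$ is a nonzero multiple of $D$. Hence
\begin{equation}\label{eq: first moment}\sum_{\xi\ne0,\ (\xi,Q)=D}I_s(\xi)\le q^{2s}/|D|.\end{equation}

Put $t=\max(0,\lfloor(m-s)/2\rfloor-\deg D)$. Since $\xi_0$ is invertible modulo $Q_0$, linear algebra provides $u$ and $v\ne0$ with $\deg v\le t$, $\deg u<\deg Q_0-t$ and $\xi_0u\equiv v\pmod{Q_0}$. Every pair counted by $I_s(\xi)$ then satisfies
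$$u(x+y)+Dvxy=Qw\quad\mbox{for some $w$ with}\quad|w|\ll q^{(3s-m)/2}+|D|q^{2s-m}.$$
This equation can be rewritten as $(Dvx+u)(Dvy+u)=u^2+DvQw$. For a given $w$ it has $\Ot(1)$ solutions if the right side is nonzero. If the right side is zero, then one of $x,y$ is determined, and the congruence determines the other. Thus
$$I_s(\xi)\lesssim1+q^{(3s-m)/2}+|D|q^{2s-m}.$$
Together with (\ref{eq: first moment}) this gives $\sum_\xi I_s(\xi)^2\lesssim q^{2s}+q^{(7s-m)/2}+q^{4s-m}$. The last term is at most the middle one.
\end{proof}

\begin{lem}\label{lem: bilinear} Let $s,t\le m$ and $|\alpha_x|,|\beta_y|\le1$, and put
$$\Sigma=q^{-s-t}\sum_{x\in\M_s}\sum_{y\in\M_t}\alpha_x\beta_y\,e_Q(c\bar x\bar y).$$
Then $|\Sigma|^4\le Gq^{m-t}C(s)$ and $|\Sigma|^8\le Gq^mC(s)C(t)$.
\end{lem}

\begin{proof} Put $p(\xi)=q^{-2s}I_s(\xi)$ and $F(\xi)=q^{-t}\sum_{y\in\M_t}e_Q(c\xi\bar y)$. Then $\sum p(\xi)\le1$ and $\sum p(\xi)^2=C(s)$. Applying Cauchy--Schwarz in $y$ and expanding the square, we get $|\Sigma|^2\le\sum_\xi p(\xi)|F(\xi)|$. Hence
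$$|\Sigma|^4\le C(s)\sum_\xi|F(\xi)|^2,\qquad|\Sigma|^8\le\Big(\sum_\xi p(\xi)|F(\xi)|^2\Big)^2\le C(s)\sum_\xi|F(\xi)|^4.$$
Multiplication by $c$ is $G$-to-one on $R/Q$. So orthogonality gives $\sum|F(\xi)|^2\le Gq^{m-t}$ and $\sum|F(\xi)|^4\le Gq^mC(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: kloosterman}] Put $U=(3j-2m)/5$. The range of $j$ ensures that $0<3U<j$ and $j-U\le m$. Let $\mu_\le$ and $\mu_>$ be the restrictions of $\mu$ to degrees at most $U$ and greater than $U$. Vaughan's identity reads
$$\mu=2\mu_\le-\mu_\le*\mu_\le*1+\mu_>*\mu_>*1.$$
The first term vanishes on $\M_j$. So our sum splits into $O(m)$ sums
$$\sum_{x\in\M_s}\sum_{y\in\M_t}\alpha_x\beta_y\,e_Q(c\bar x\bar y),\qquad s+t=j,\quad\alpha_x,\beta_y\lesssim1.$$
In each of them either $s\le U$ and $\beta_y=1$, or else both $s$ and $t$ exceed $U$. (In the second term of the identity $s\le2U$, so $t\ge j-2U>U$.)

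In the first case Lemma \ref{lem: kl} gives the bound $\Ot(Gq^{U+3m/4})$, and $U+3m/4=3j/5+7m/20$.

In the second case we may assume by symmetry that $U<s\le t$, and then $t\le m$. If $s\le m/3$, Lemma \ref{lem: energy} gives $C(s)\lesssim q^{-2s}$. By the first bound of Lemma \ref{lem: bilinear} the sum is
$$\lesssim Gq^{j+(m-t-2s)/4}\le Gq^{j+(m-j-U)/4}=Gq^{3j/5+7m/20}.$$
If $s>m/3$, Lemma \ref{lem: energy} gives $C(s)C(t)\lesssim q^{-m-j/2}$. By the second bound of Lemma \ref{lem: bilinear} the sum is $\Ot(Gq^{15j/16})$. This proves Theorem \ref{thm: kloosterman}, and with it Theorem \ref{thm: main}.
\end{proof}

\end{document}
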